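\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[hmargin=2.4cm,vmargin=2.4cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ls}{\lesssim}
\newcommand{\nb}{\nabla}
\newcommand{\sg}{\operatorname{sym}\!\nabla}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{A dimension-independent H\"older exponent\\ for the Nash--Kuiper theorem}
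\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Nash--Kuiper theorem in codimension one holds in $C^{1,\alpha}$ for every $\alpha<1/5$, on compact orientable manifolds of every dimension. The exponents available before tend to zero as the dimension grows. The proof uses a step for the isometric immersion equation that is analogous to the Newton step used for the Onsager problem in fluids.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the isometric immersion equation in codimension one. Given a Riemannian manifold $(M,g)$ of dimension $n\geq2$, one seeks a map $u:M\to\R^{n+1}$ with
\begin{equation}\label{eq:iso}
g_u=g,\qquad (g_u)_{ij}:=\partial_iu\cdot\partial_ju .
\end{equation}
An immersion is called \emph{short} if $g_u\leq g$. The behavior of solutions to \eqref{eq:iso} depends strongly on their regularity:
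\begin{enumerate}
\item Solutions of class $C^2$ are constrained by the Gauss equation. For instance, a $C^2$ isometric immersion of the unit sphere cannot lie in a ball of radius less than $1$. (Consider the point farthest from the center.)
\item Solutions of class $C^1$ are flexible. By the theorem of Nash and Kuiper \cite{nash,kuiper}, every short immersion of a compact manifold is a uniform limit of $C^1$ isometric immersions.
\item For closed surfaces of positive curvature, rigidity persists in $C^{1,\alpha}$ when $\alpha>2/3$. This result is due to Borisov; see \cite{CDS} for a short proof and references.
\end{enumerate}
Let $\alpha_n$ be the supremum of those $\alpha$ for which the approximation in (2) can be done in $C^{1,\alpha}$, for all smooth compact orientable $n$-manifolds. Two problems arise:
\begin{enumerate}[label=\roman*)]
\item Determine $\alpha_n$.
\item Decide whether $\alpha_n$ is bounded below by a positive constant independent of $n$.
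\end{enumerate}
We answer the second problem in the affirmative. The first remains open.

We add a few comments on these problems.
\begin{enumerate}
\item Problem (i) is the geometric counterpart of Onsager's conjecture for the Euler equations; see the survey \cite{DSsurvey}. The value $1/2$ has been proposed by Gromov \cite{gromov}, while the analogy with fluids suggests $1/3$. Either value would imply a positive answer to (ii).
\item The difficulty in (ii) is that the metric has $n(n+1)/2$ components while a hypersurface has one normal direction. A corrugation along the normal corrects one rank-one piece of the error, and it must oscillate much faster than the corrugation before it. In earlier schemes the number of such jumps in frequency needed to reduce the whole error grows with $n$.
\end{enumerate}

Our main results are the following.

\begin{thm}\label{thm:sphere}
For every $n\geq2$, $\alpha<1/5$ and $r>0$, the round unit sphere $S^n$ has an isometric embedding of class $C^{1,\alpha}$ into a ball of radius $r$ in $\R^{n+1}$.
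\end{thm}

\begin{thm}[h-Principle]\label{thm:h}
Let $(M,g)$ be a smooth compact orientable Riemannian manifold of dimension $n\geq2$, with or without boundary, and let $\bar u:M\to\R^{n+1}$ be a smooth short immersion. For every $\alpha<1/5$ and $\eta>0$ there is an isometric immersion $u\in C^{1,\alpha}(M;\R^{n+1})$ with $\|u-\bar u\|_{C^0}<\eta$. If $\bar u$ is an embedding, then $u$ can be taken to be an embedding.
\end{thm}

Theorem~\ref{thm:sphere} is the case of Theorem~\ref{thm:h} in which $\bar u$ is a small round sphere. Theorem~\ref{thm:h} is deduced in Section~\ref{sec:hprinciple} from an approximation result, Theorem~\ref{thm:approx}.

The earlier results known to us are as follows. On domains in $\R^n$, the range $\alpha<1/(1+n+n^2)$ was announced by Borisov and proved by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. It was enlarged to $\alpha<1/5$ for $n=2$ in \cite{DIS}, to $\alpha<1/(1+n^2-n)$ by Cao, Hirsch and Inauen \cite{CHI}, and to $\alpha<1/(2n-1)$ by Inauen \cite{inauen}. On closed manifolds, Cao and Sz\'ekelyhidi \cite{CS} obtained $\alpha<1/5$ for $n=2$ and $\alpha<1/(1+n+n^2)$ for $n\geq3$. Theorem~\ref{thm:h} therefore improves the local exponent for all $n\geq4$, and the exponent of \cite{CS} for all $n\geq3$. On domains it equals the exponent of \cite{inauen} for $n=3$, and it is weaker than the exponent $1/3$ of \cite{CHI} for $n=2$. Several of these works allow metrics of finite regularity, which we do not consider.

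Four ideas go into the removal of the dimension from the exponent.
\begin{enumerate}
\item We use what we call a Newton step, by analogy with that of Giri and Radu \cite{GR} and Isett and Looi \cite{IL}, an idea with roots in \cite{CL}. Its principle is that the error need not be canceled in the form in which it is given. One first uses the linearized equation to trade it for an error made of one-dimensional pieces. For fluids the trade is made by oscillating in time. For \eqref{eq:iso}, tangential displacements produce all symmetric gradients $\sg w$, and our trade is based on the identity
\begin{equation}\label{eq:merge}
(\om+df)^2=\om^2+df^2+\sg(2f\om)-2f\,\sg\om .
\end{equation}
If $f$ is small and $df^2$ is close to $\om'^2$ modulo a symmetric gradient, then \eqref{eq:merge} replaces the two pieces $\om^2$ and $\om'^2$ by the single piece $(\om+df)^2$. The normal direction is not used, so any number of disjoint pairs can be merged at the same frequency.
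\item We arrange the pieces of the error in a line. At each step, every third piece is merged into its predecessor and leaves a small remainder in its place. Only the first piece in the line is ever canceled by a normal corrugation. The line takes a number of steps depending on the dimension to get started. After that, the whole error decays at a rate that does not depend on the dimension.
\item The merging produces new errors, and these must not refill the directions that have already been emptied. We therefore measure sizes and frequencies in the metric given by the error itself. This metric is very anisotropic, but it is slowly varying in the sense of H\"ormander \cite{hormander}.
\item The one-forms to be merged are not closed, so each is realized by many nearly parallel wave packets. We write the interactions of these packets as symmetric gradients. This computation plays the role of the divergence form principle in \cite{IL}. Integration by parts of this type was used for isometric immersions in \cite{CHI}.
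\end{enumerate}
We also borrow frequency energy levels and high order mollification from \cite{isett}. The absorption of small errors into the amplitudes goes back to K\"all\'en \cite{kallen}, and the model equation of Section~\ref{sec:newton} is a version of the Monge--Amp\`ere system studied in \cite{LP}.

\subsection{Notation}\label{sec:notation}

For one-forms we write $\om\odot\om'=\frac12(\om\otimes\om'+\om'\otimes\om)$ and $\om^2=\om\odot\om$. For vector-valued maps, $du\odot dv=\sum_k du^k\odot dv^k$. The symbol $\sg w$ denotes the symmetric part of the covariant derivative of a one-form, so that
\[
\sg(f\om)=df\odot\om+f\,\sg\om .
\]
We use the Levi-Civita connection of $g$ on $M$ and the flat connection on $\R^m$. The $C^j$ norm is $\|\cdot\|_j$. For $\la\geq1$ we write
\[
F\in O(A;\la)\quad\text{if}\quad \|F\|_j\ls_j A\la^j\ \text{ for all } j\geq0 .
\]
Implicit constants may depend on $(M,g)$, on the parameters $J,\ep$ introduced below, and on the order of differentiation. They never depend on $u$, $\de$, $\Xi$, $\La$ or $\la$.

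We may assume that $M$ is connected. Fix a smooth embedding $\iota:M\to\R^m$, and a smooth metric $\bar g$ on $\R^m$ that is Euclidean outside a compact set and has $\iota^*\bar g=g$. We use three standard tools.
\begin{itemize}
\item There is a linear operator $\Ext$ from symmetric two-tensors on $M$ to symmetric two-tensors on $\R^m$ with $\iota^*\Ext T=T$ and $\|\Ext T\|_j\ls\|T\|_j$ for all $j$. (Use a tubular neighborhood, and the extension of \cite{seeley} at the boundary.)
\item For any fixed $L$ there are smoothing operators $S_\ell$ on $M$, $0<\ell\leq 1$, with
\begin{equation}\label{eq:smoothing}
\|S_\ell F\|_j\ls\ell^{i-j}\|F\|_i\quad(i\leq j),\qquad \|F-S_\ell F\|_j\ls\ell^{i-j}\|F\|_i\quad(j\leq i\leq L+1).
\end{equation}
\item One has the interpolation inequality $\|F\|_j\ls\|F\|_0^{1-j/i}\|F\|_i^{j/i}$ for $0\leq j\leq i$.
\end{itemize}
Finally, fix $c_0\in(0,1/10)$ so small that
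\begin{equation}\label{eq:c0}
\|T\|_0\leq2c_0\quad\Longrightarrow\quad \bar g+\Ext T\geq\bar g/2 .
\end{equation}

\section{The main lemma}

Fix an integer $J\geq m+1$ and parameters
\begin{equation}\label{eq:params}
0<\ep\leq\frac1{24J+8m+8},\qquad L=\lceil2/\ep\rceil .
\end{equation}

\begin{defn}\label{defn:levels}
Let $0<\de<1/2$ and $\Xi\geq\de^{-1}$. A smooth map $u:M\to\R^{n+1}$ has \textbf{frequency energy levels} below $(\Xi,\de)$ if
\[
\|g_u-(1-\de)g\|_0\leq c_0\de,\qquad \|du\|_j\leq\de^{1/2}\Xi^j\quad\text{for }1\leq j\leq L .
\]
\end{defn}

\begin{lem}[Main Lemma]\label{lem:main}
There is $\de_*>0$, depending only on $(M,g)$, $J$ and $\ep$, with the following property. Let $u$ have frequency energy levels below $(\Xi,\de)$ with $\de\leq\de_*$, and put $\La=\de^{-\ep}$. Then there is a map $\hat u$ with frequency energy levels below
\begin{equation}\label{eq:newlevels}
(\hat\Xi,\hat\de)=\big(\La^{5J+m+4}\,\Xi,\ \La^{-(2J-2m-1)}\de\big)
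\end{equation}
such that
\begin{equation}\label{eq:increments}
\|\hat u-u\|_0\ls\de^{1/2}\Xi^{-1},\qquad \|\hat u-u\|_1\ls\de^{1/2}\La^m,\qquad \|\hat u-u\|_2\ls\de^{1/2}\hat\Xi .
\end{equation}
\end{lem}

\begin{rem}
We will take $J$ much larger than $m$. Then $\de^{1/2}$ decreases by about $\La^{J}$ while the frequency grows by about $\La^{5J}$, which accounts for the exponent $1/5$. The dimension enters only through the terms of \eqref{eq:newlevels} that do not grow with $J$.
\end{rem}

\subsection{Summary}

The core of the proof is Proposition~\ref{prop:newton}, which solves a model equation on $\R^m$ by $6J$ Newton steps. A single step is Proposition~\ref{prop:step}, and it uses the corrugations of Lemma~\ref{lem:corr}. The steps are summed in Section~\ref{sec:sum}. In Section~\ref{sec:convex} we turn the solution of the model equation into a perturbation of $u$. The new error is estimated in \eqref{eq:newerror} and the new derivative bounds are checked in \eqref{eq:newderiv}.

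\section{The Newton step}\label{sec:newton}

Throughout this section we work on $\R^m$ and prove the following.

\begin{prop}\label{prop:newton}
Let $J\geq1$ and $\la\geq1$. Let $R\in O(1;\la)$ and $B\in O(\la;\la)$ be symmetric two-tensors on $\R^m$ with $R\gtrsim\mathrm{Id}$. Let $\La$ be sufficiently large, and put $\hat\la=\La^{5J+m+2}\la$. Then there are a function $v$ and a one-form $w$ with
\begin{equation}\label{eq:model}
\|dv^2+2vB-R-\sg w\|_0\ls\La^{2m-2J}
\end{equation}
and
\begin{equation}\label{eq:vwbounds}
v\in O(\la^{-1};\hat\la),\quad dv\in O(\La^m;\hat\la),\quad \nb^2v\in O(\La^{m-J}\hat\la;\hat\la),\quad w\in O(\La^m\la^{-1};\hat\la).
\end{equation}
The implicit constants and the lower bound for $\La$ depend only on $m$, $J$ and the constants in the hypotheses.
\end{prop}

\subsection{Anisotropic length scales}

A \emph{coframe} $\xi=(\xi_1,\dots,\xi_m)$ is a family of smooth one-forms that is a basis at every point. Let $|\cdot|_\xi$ be the pointwise norm on tensors for which $\xi$ is orthonormal.

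\begin{defn}
A tensor field $F$ belongs to $\cS(\xi,\la)$ if $|\nb^jF|_\xi\ls_j\la^j$ on $\R^m$ for all $j\geq0$. The coframe $\xi$ is \textbf{$\la$-regular} if each $\xi_i$ belongs to $\cS(\xi,\la)$.
\end{defn}

The following two facts follow from the product and chain rules.
\begin{enumerate}[label=(S\arabic*)]
\item The class $\cS(\xi,\la)$ is closed under sums, tensor products and contractions, and $\nb$ maps it into $\la\cS(\xi,\la)$. It contains every smooth function of scalar members whose values stay in a fixed compact subset of the domain of the function.
\item Let $\xi$ be $\la$-regular. Then the dual frame lies in $\cS(\xi,\la)$, so a tensor is in this class if and only if its $\xi$-components are. Suppose $\xi'=N\xi$ for a matrix $N$ such that $N$ and $N^{-1}$ have entries in $\cS(\xi,\la)$. Then $\xi'$ is $\la$-regular and $\cS(\xi',\la)=\cS(\xi,\la)$.
\end{enumerate}

Given $\cR\subseteq\{1,\dots,m\}$, the \emph{tightening} of $\xi$ along $\cR$ is the coframe
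\[
\theta_i=\La^{-1/2}\xi_i\quad(i\in\cR),\qquad\theta_i=\xi_i\quad(i\notin\cR).
\]
A covariant tensor of rank $k$ obeys $|F|_\xi\leq|F|_\theta\leq\La^{k/2}|F|_\xi$. Hence:
\begin{enumerate}[label=(S\arabic*),resume]
\item A scalar in $\cS(\xi,\la')$ belongs to $\cS(\theta,\La^{1/2}\la')$, for any $\la'$. If $\xi$ is $\la$-regular, then $\theta$ is $\La\la$-regular, since $|\nb^j\theta_i|_\theta\ls\La^{(j+1)/2}\la^j\leq(\La\la)^j$ for $j\geq1$.
\end{enumerate}

We need a partition of unity adapted to $\xi$ with a vanishing first moment. It is constructed in the Appendix.

\begin{lem}\label{lem:partition}
Let $\xi$ be $\la$-regular and let $0<h\leq1$. There are a locally finite family of real functions $\chi_c$, points $x_c$, and positive integers $\gamma_c\ls1$ with these properties.
\begin{enumerate}[label=(\alph*)]
\item The $\chi_c$ belong to $\cS(\xi,\la/h)$ uniformly in $c$. Moreover $\sum_c\chi_c^2=1$ and $\sum_c\chi_c^2(x)(x_c-x)=0$.
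\item The point $x_c$ and the support of $\chi_c$ lie in a convex set $U_c$. The norms $|\cdot|_\xi$ at any two points of $U_c$ are uniformly comparable, and in these norms $U_c$ has diameter $\ls h/\la$.
\item Each $\supp\chi_c$ meets a bounded number of the other supports. If it meets $\supp\chi_{c'}$ with $c'\neq c$, then $\gamma_c\neq\gamma_{c'}$.
\end{enumerate}
\end{lem}

\subsection{Corrugating a one-form}

The next lemma realizes $\om^2$ as $df^2$, up to a symmetric gradient and a small error. The form $\om$ need not be closed.

\begin{lem}\label{lem:corr}
Let $\xi$ be $\la$-regular and let $\theta$ be a tightening of $\xi$. Let $K\geq\La$ and $\mu=K\la$, and write $\cS'=\cS(\theta,\mu)$. Suppose that $\om\in\cS(\xi,\la)$ is a one-form with $|\om|_\theta\ls1$. Then there are functions $f\in\mu^{-1}\cS'$ and $\sigma\in\cS'$ such that
\begin{equation}\label{eq:corr}
df=\sigma\om+r,\qquad df^2=\om^2+\sg w+E,
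\end{equation}
where the $\xi$-components of $r$, $w$ and $E$ lie in $K^{-1/2}\cS'$, $\mu^{-1}\cS'$ and $K^{-1}\cS'$ respectively.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:partition} with $h=K^{-1/2}$, so that $\la/h=h\mu$. Let $\om_c$ be the constant covector $\om(x_c)$. Call a tensor an \emph{amplitude} if it obeys the bounds of $\cS(\xi,h\mu)$. Thus $\mu^{-1}\nb$ applied to an amplitude is $h$ times an amplitude. By (b), $h^{-1}(\om_c-\om)$ is an amplitude on $U_c$.

By (S2) and (S3), the $\xi$-components of an amplitude lie in $\cS(\theta,\La^{1/2}h\mu)\subseteq\cS'$. On $U_c$ we have $|\om_c|_\theta\ls1+\La^{1/2}h\ls1$, so $e^{\pm i\gamma_c\mu\,\om_c\cdot x}$ obeys the bounds of $\cS'$ there. Consequently, an amplitude supported in $U_c$ multiplied by such exponentials has $\xi$-components in $\cS'$. The same holds for sums of these products with bounded overlap. Each of the required bounds will follow from this observation.

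Define
\[
f=\sum_c\frac{\sqrt2}{\gamma_c\mu}\,\chi_c\sin(\gamma_c\mu\,\om_c\cdot x),\qquad \sigma=\sum_c\sqrt2\,\chi_c\cos(\gamma_c\mu\,\om_c\cdot x).
\]
Then $f\in\mu^{-1}\cS'$ and $\sigma\in\cS'$. The remainder
\[
r=\sqrt2\sum_c\Big(\chi_c(\om_c-\om)\cos(\gamma_c\mu\,\om_c\cdot x)+\frac{d\chi_c}{\gamma_c\mu}\sin(\gamma_c\mu\,\om_c\cdot x)\Big)
\]
has $\xi$-components in $h\cS'$, as claimed.

To compute $df^2$, introduce indices $I=(c,\pm)$ with $\gamma_I=\pm\gamma_c$, and write
\[
df=\sum_Ie^{i\gamma_I\mu\,\om_c\cdot x}V_I,\qquad V_I=\frac1{\sqrt2}\Big(\chi_c\om_c+\frac{d\chi_c}{i\gamma_I\mu}\Big).
\]

\emph{Conjugate pairs.} The pairs $(c,\pm),(c,\mp)$ contribute
\[
\sum_c\chi_c^2\om_c^2+\sum_c(\gamma_c\mu)^{-2}d\chi_c^2 .
\]
The second sum is $h^2$ times an amplitude. For the first, put $Q=\om^2\in\cS(\xi,\la)$ and expand
\[
Q(x_c)=Q(x)+(x_c-x)\cdot\nb Q(x)+T_c(x).
\]
On $U_c$ we have $|T_c|_\xi\ls h^2$ and $|\nb T_c|_\xi\ls h\la$, and $|\nb^jT_c|_\xi\ls\la^j$ for $j\geq2$. Hence $h^{-2}T_c$ is an amplitude on $U_c$. By (a), $\sum_c\chi_c^2\om_c^2=\om^2+\sum_c\chi_c^2T_c$. So the conjugate pairs give $\om^2$ plus $h^2$ times an amplitude.

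\emph{Other pairs.} Let $I=(c,\pm)$ and $I'=(c',\pm)$, with independent signs, be a non-conjugate pair whose supports meet. By (c), the integer $p=\gamma_I+\gamma_{I'}$ is nonzero. The phase of the product is $p\mu\,\kappa\cdot x$, where $\kappa$ is the constant covector
\[
\kappa=p^{-1}(\gamma_I\om_c+\gamma_{I'}\om_{c'}).
\]
Since $|\om_c-\om_{c'}|_\xi\ls h$, both $\om_c$ and $\om_{c'}$ are within $O(h)$ of $\kappa$. Thus $V_I-\chi_c\kappa/\sqrt2$ is $h$ times an amplitude, and similarly for $V_{I'}$. It follows that
\[
V_I\odot V_{I'}=\kappa\odot(a\kappa+hb)+h^2b',\qquad a=\chi_c\chi_{c'}/2,
\]
with amplitudes $b$ and $b'$ supported in $\supp\chi_c\cap\supp\chi_{c'}$. Set
\[
w_{II'}=e^{ip\mu\,\kappa\cdot x}\Big(\frac{a\kappa+hb}{ip\mu}+\frac{da}{(p\mu)^2}\Big).
\]
When we differentiate, the two terms containing $\kappa\odot da$ cancel, leaving
\[
\sg w_{II'}=e^{ip\mu\,\kappa\cdot x}\Big(\kappa\odot(a\kappa+hb)+\frac{h\,\sg b}{ip\mu}+\frac{\nb^2a}{(p\mu)^2}\Big).
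\]
The last two terms in the bracket are $h^2$ times amplitudes. So this pair contributes $\sg w_{II'}$ plus an error with $\xi$-components in $h^2\cS'$. Taking for $w$ the real part of $\sum w_{II'}$ proves \eqref{eq:corr}.
\end{proof}

\subsection{Setting up the Newton iteration}

Put
\[
K=\La^{1+1/(6J)},\qquad \la_s=K^s\la\qquad(0\leq s\leq6J).
\]
At step $s$ we split the indices $\{1,\dots,m\}$ according to residues modulo $3$:
\[
\cR_s=\{i:i+s\equiv0\},\qquad\cC_s=\{i:i+s\equiv1\},\qquad\cA_s=\{i:i+s\equiv2\}.
\]
We call these indices \emph{resting}, \emph{carrying} and \emph{absorbed}. An absorbed index $a\geq2$ will be merged into the carrier $a-1$. The index $a=1$, when it is absorbed, will go into $v$. Note that $\cR_{s+1}=\cA_s$.

\begin{defn}\label{defn:state}
A \textbf{state at step $s$} consists of a coframe $\xi$ and symmetric two-tensors $R$ and $B$ with the following properties, where $\theta$ is the tightening of $\xi$ along $\cR_s$.
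\begin{enumerate}[label=(\roman*)]
\item The coframe $\xi$ is $\la_s$-regular, and $B\in\la_s\cS(\xi,\la_s)$.
\item We have $R=\sum_{i,j}G_{ij}\,\theta_i\odot\theta_j$, where the symmetric matrix $G$ has entries in $\cS(\xi,\la_s)$ and $G\gtrsim\mathrm{Id}$.
\item The Euclidean lengths obey $|\theta_i|\ls\La^{m/6-\lfloor(i+s)/3\rfloor/2}$.
\end{enumerate}
\end{defn}

In words, the error $R$ is comparable to $\sum\theta_i^2$, while derivatives are controlled in the larger metric $\sum\xi_i^2$. The latter is comparable to the error at the previous step.

The data of Proposition~\ref{prop:newton} give a state at step $0$. Indeed, take $\theta_i=dx_i$, and let $\xi$ be the constant coframe whose tightening along $\cR_0$ is $\theta$. For covariant tensors $|F|_\xi\leq|F|$, so (i) and (ii) hold. The exponent in (iii) is nonnegative when $s=0$.

\subsection{Newton step: the estimates}

\begin{prop}\label{prop:step}
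Let $(\xi,R,B)$ be a state at step $s<6J$, and let $\La$ be sufficiently large. Put $\mu=\la_{s+1}$ and $\cS'=\cS(\theta,\mu)$. Then there are a function $\phi\in\mu^{-1}\cS'$, a one-form $w$ with $\xi$-components in $\mu^{-1}\cS'$, and a state $(\xi',R',B')$ at step $s+1$, such that
\begin{equation}\label{eq:step}
R'+d\phi^2+2\phi B=R+\sg w,\qquad B'=B-\nb^2\phi .
\end{equation}
\end{prop}

\begin{proof}
We drop the subscript $s$ from $\cR,\cC,\cA$. By (S3), $\theta$ is $\mu$-regular and the scalars of $\cS(\xi,\la_s)$ lie in $\cS'$. In this proof a \emph{combination} is a linear combination with coefficients in $\cS'$.

\paragraph{Decomposing the error.}
Order the indices by listing those outside $\cR$ in increasing order, followed by those in $\cR$. Let $G=U^TU$ be the Cholesky factorization, with $U$ upper triangular for this order. By (S1), the entries of $U$ and $U^{-1}$ lie in $\cS(\xi,\la_s)$. Then
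\[
R=\sum_j\om_j^2,\qquad\om_j=\sum_lU_{jl}\theta_l,
\]
with $\om_j\in\cS(\xi,\la_s)$ and $|\om_j|_\theta\ls1$. For $j\in\cR$, the form $\om_j$ involves only the $\theta_l$ with $l\in\cR$. For $j\notin\cR$ we have
\begin{equation}\label{eq:omegabar}
\om_j=\bar\om_j+\sum_{l\in\cR}U_{jl}\theta_l,\qquad\bar\om_j:=\sum_{l\geq j,\ l\notin\cR}U_{jl}\theta_l .
\end{equation}

\paragraph{Merging.}
For each $a\in\cA$, apply Lemma~\ref{lem:corr} to $(1-\La^{-1})^{1/2}\om_a$, with $\la_s$ in place of $\la$. We obtain $f_a\in\mu^{-1}\cS'$ and $\sigma_a\in\cS'$ with
\[
df_a=\sigma_a\om_a+r_a,\qquad df_a^2=(1-\La^{-1})\om_a^2+\sg w_a+E_a .
\]
All quantities with index $m+1$ are understood to be zero. Let $\phi=f_1$ if $1\in\cA$, and $\phi=0$ otherwise. Define
\[
\tilde\om_j=\om_j+df_{j+1}\quad(j\in\cC),\qquad\tilde\om_a=\La^{-1/2}\om_a\quad(a\in\cA),\qquad\tilde\om_i=\om_i\quad(i\in\cR).
\]
Each $f_a$ is used exactly once, either in $\tilde\om_{a-1}$ or as $\phi$. Hence \eqref{eq:merge} gives
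\[
\sum_j\tilde\om_j^2+d\phi^2+2\phi B=R+\sg w+E,
\]
where
\[
w=\sum_{a\in\cA}w_a+2\sum_{j\in\cC}f_{j+1}\om_j,\qquad E=\sum_{a\in\cA}E_a-2\sum_{j\in\cC}f_{j+1}\sg\om_j+2\phi B .
\]
Thus \eqref{eq:step} holds with
\[
R':=\sum_j\tilde\om_j^2-E .
\]
The form $w$ has the required bounds. The tensors $\sg\om_j$ and $B$ have $\xi$-components in $\la_s\cS'$, and $\la_s/\mu=K^{-1}$. So $E$ has $\xi$-components in $K^{-1}\cS'$.

\paragraph{The new coframe.}
Define
\begin{equation}\label{eq:newframe}
\xi'_j=\bar\om_j+\sigma_{j+1}\bar\om_{j+1}\quad(j\in\cC),\qquad\xi'_a=\bar\om_a\quad(a\in\cA),\qquad\xi'_i=\theta_i\quad(i\in\cR).
\end{equation}
The matrix expressing $\xi'$ in terms of $\theta$ is triangular. Its entries lie in $\cS'$, and its diagonal entries are $U_{jj}$ or $1$. So its inverse has entries in $\cS'$. By (S2), $\xi'$ is $\mu$-regular and $\cS(\xi',\mu)=\cS'$.

Next, we have
\[
|\nb^jB|_\theta\ls\La^{1+j/2}\la_s^{j+1}\leq\mu^{j+1}
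\]
and $\nb^2\phi\in\mu\cS'$. Therefore $B'\in\mu\cS'$, and (i) holds at step $s+1$.

Let $\theta'$ be the tightening of $\xi'$ along $\cR_{s+1}=\cA$. By \eqref{eq:omegabar} and \eqref{eq:newframe}, each $\xi'_j$ is a combination of the $\theta_l$ with $l\geq j$. The bound in (iii) is nonincreasing in the index, so $\xi'_j$ obeys the same bound as $\theta_j$. In passing from $s$ to $s+1$, that bound is multiplied by $\La^{-1/2}$ if $j\in\cA$ and is unchanged otherwise. Hence $\theta'$ satisfies (iii) at step $s+1$.

\paragraph{The new error.}
It remains to check (ii). The key point is that
\begin{equation}\label{eq:key}
\text{each $\xi_l$ is $\La^{1/2}$ times a combination of the forms $\theta'_j$.}
\end{equation}
For $l\in\cR$ this holds because $\xi_l=\La^{1/2}\theta_l=\La^{1/2}\theta'_l$. For $l\notin\cR$, the form $\xi_l=\theta_l$ is a combination of the $\xi'_j$, and each $\xi'_j$ equals $\theta'_j$ or $\La^{1/2}\theta'_j$.

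By \eqref{eq:key}, the $\theta'$-components of $E$ lie in $(\La/K)\cS'$, and those of $r_a$ lie in $(\La/K)^{1/2}\cS'$. From \eqref{eq:omegabar} and \eqref{eq:newframe},
\begin{align*}
\tilde\om_j&=\theta'_j+\sum_{l\in\cR}(U_{jl}+\sigma_{j+1}U_{j+1,l})\theta'_l+r_{j+1}&&(j\in\cC),\\
\tilde\om_a&=\theta'_a+\La^{-1/2}\sum_{l\in\cR}U_{al}\theta'_l&&(a\in\cA),\\
\tilde\om_i&=\sum_{l\in\cR}U_{il}\theta'_l&&(i\in\cR).
\end{align*}
Without the terms $r_{j+1}$, these formulas read $\tilde\om=N\theta'$. Here $N$ has entries in $\cS'$ and is block triangular, with diagonal blocks $\mathrm{Id}$ and $(U_{il})_{i,l\in\cR}$. In particular $N^{-1}$ is bounded. The matrix $G'$ of $R'$ in the coframe $\theta'$ therefore has entries in $\cS'$ and satisfies
\[
G'=N^TN+O\big((\La/K)^{1/2}\big).
\]
Since $\La/K=\La^{-1/(6J)}$, we have $G'\gtrsim\mathrm{Id}$ once $\La$ is large. This proves (ii).
\end{proof}

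\begin{rem}
The resting indices are needed for \eqref{eq:key}. If a form that had just been tightened were used as a carrier, the factor $\La^{1/2}$ would become $\La$, and we would need $K\gg\La^2$.
\end{rem}

\subsection{Errors after the Newton step}\label{sec:sum}

\begin{proof}[Proof of Proposition~\ref{prop:newton}]
Starting from the state at step $0$, apply Proposition~\ref{prop:step} for $s=0,\dots,6J-1$. The constants change at each step, but the number of steps is fixed. Denote the resulting objects by $R_s,B_s,\phi_s,w_s$, and put $v_s=\sum_{s'<s}\phi_{s'}$. Then $B_s=B-\nb^2v_s$. Since
\[
2\,dv_s\odot d\phi_s=\sg(2\phi_s\,dv_s)-2\phi_s\nb^2v_s,
\]
we have
\[
(dv_{s+1}^2+2v_{s+1}B)-(dv_s^2+2v_sB)=d\phi_s^2+2\phi_sB_s+\sg(2\phi_s\,dv_s).
\]
We sum over $s$ and use \eqref{eq:step}. With $v=v_{6J}$ and $w=\sum_s(w_s+2\phi_s\,dv_s)$, the result is
\[
dv^2+2vB+R_{6J}=R+\sg w .
\]

We now pass to Euclidean norms. By (iii), the forms $\theta_i$ and $\xi_i$ at step $s$ have length $\ls\rho_s:=\La^{m-s/6}$. A covariant tensor of rank $k$ thus satisfies $|F|\ls\rho_s^k|F|_\theta$. In particular $|R_{6J}|\ls\rho_{6J}^2=\La^{2m-2J}$, which is \eqref{eq:model}.

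For $s<6J$ we have $\La\la\leq\la_{s+1}\leq\La^{s+2}\la$, and so
\[
\la_{s+1}\rho_s\leq\La^{5s/6-5J}\hat\la\leq\hat\la .
\]
The bound $\phi_s\in\la_{s+1}^{-1}\cS(\theta,\la_{s+1})$ gives $|\nb^j\phi_s|\ls\la_{s+1}^{-1}(\la_{s+1}\rho_s)^j$ for all $j\geq 0$. Hence $\phi_s\in O(\la^{-1};\hat\la)$ and $d\phi_s\in O(\La^m;\hat\la)$. For $j\geq1$ it also gives
\[
|\nb^{j+1}\phi_s|\ls\rho_s(\la_{s+1}\rho_s)^j\leq\La^{m+2s/3-5J}\hat\la^j\leq\La^{m-J}\hat\la^j .
\]
These estimates prove the bounds on $v$ in \eqref{eq:vwbounds}. They also show that $\phi_s\,dv_s\in O(\La^m\la^{-1};\hat\la)$. Finally, $\xi_i\in\La^{1/2}\cS(\theta,\la_{s+1})$, so $w_s\in\la^{-1}\cS(\theta,\la_{s+1})$. Therefore $|\nb^jw_s|\ls\la^{-1}\rho_s\hat\la^j$, which completes the bound on $w$.
\end{proof}

\section{Convex integration}\label{sec:convex}

We now prove the Main Lemma. Let $u$, $\Xi$, $\de$ and $\La=\de^{-\ep}$ be as in its statement, and set
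\[
\ell=(\La\Xi)^{-1},\qquad\la=\La^2\Xi,\qquad\Gamma=\La^m\hat\Xi/\la=\La^{5J+2m+2}.
\]
The frequency $\hat\la$ of Proposition~\ref{prop:newton} then equals $\hat\Xi$. The choice \eqref{eq:params} gives
\begin{equation}\label{eq:small}
\de^{1/2}\Gamma^2\leq\La^{-2J},\qquad\La^{-L}\leq\de^2 .
\end{equation}
We assume throughout that $\de$ is small, so that $\La$ is large.

\subsection{Regularizing the immersion and the error}

After a translation we have $\|u\|_0\ls1$, and hence $\|u\|_{j+1}\ls\de^{1/2}\Xi^j$ for $1\leq j\leq L$. Let $u_\ell=S_\ell u$. By \eqref{eq:smoothing} and \eqref{eq:small},
\begin{equation}\label{eq:moll}
\|u-u_\ell\|_j\ls\de^2\ell^{1-j}\quad(j=0,1),\qquad\|u_\ell\|_{j+1}\ls\de^{1/2}\Xi\,\ell^{1-j}\quad(j\geq1).
\end{equation}
Thus $u_\ell$ is an immersion with $g_{u_\ell}\geq g/2$. Since $M$ is orientable, $u_\ell$ has a unit normal $\nu$, which is a smooth function of the point and of $du_\ell$. Using $\de^{1/2}\Xi\geq1$, we get
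\begin{equation}\label{eq:normal}
du_\ell,\ \nu\in O(1;\ell^{-1}),\qquad\nb du_\ell,\ d\nu\in O(\de^{1/2}\la;\la).
\end{equation}

The error that we will cancel is
\[
\tilde R=(1-\hat\de)g-g_{u_\ell}.
\]
Since $\hat\de\leq\de/\La$, Definition~\ref{defn:levels} and \eqref{eq:moll} give $\|\tilde R-\de g\|_0\leq2c_0\de$. By \eqref{eq:normal}, $\|\tilde R\|_i\ls\ell^{-i}$ for all $i$. Interpolating with $i=\max\{j,\lceil1/\ep\rceil\}$ gives
\[
\|\tilde R\|_j\ls\de^{1-j/i}\ell^{-j}\leq\de(\La/\ell)^j .
\]
That is, $\tilde R\in O(\de;\la)$.

\subsection{The correction}

On $\R^m$ define
\[
R=\bar g+\Ext(\de^{-1}\tilde R-g),\qquad B=\de^{-1/2}\Ext(du_\ell\odot d\nu).
\]
By \eqref{eq:c0} and the bounds above, $R$ and $B$ satisfy the hypotheses of Proposition~\ref{prop:newton}. Let $v$ and $w$ be given by that proposition, and put
\[
V=\de^{1/2}\,v\circ\iota,\qquad W=\de\,\iota^*w .
\]
Writing $w=\sum_kw_k\,dx_k$, we have
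\[
\iota^*(\sg w)=\sg(\iota^*w)-\sum_k(w_k\circ\iota)\nb^2\iota_k .
\]
The last sum is $O(\La^m/\la)=O(\de\La^m)$, because $\la\geq\de^{-1}$. Pulling back \eqref{eq:model} and multiplying by $\de$ therefore gives
\begin{equation}\label{eq:modelM}
\|dV^2+2V\,du_\ell\odot d\nu-\tilde R-\sg W\|_0\ls\de\La^{2m-2J}+\de^2\La^m .
\end{equation}

Let $X$ be the vector field that is $g$-dual to $-W/2$, so that $\cL_Xg=-\sg W$. The new map is
\[
\hat u=u_\ell+V\nu+Z,\qquad Z=du_\ell(X).
\]
Here $V\nu$ is the sum of the normal corrugations, and the tangential term $Z$ is the Newton correction. From \eqref{eq:vwbounds} and \eqref{eq:normal},
\begin{equation}\label{eq:VZ}
V\in O(\de^{1/2}\la^{-1};\hat\Xi),\qquad\|dV\|_0\ls\de^{1/2}\La^m,\qquad X,\ Z\in O(\de\La^m\la^{-1};\hat\Xi).
\end{equation}
In particular $\|X\|_1+\|Z\|_1\ls\de\Gamma$.

\subsection{The error terms}

We use $\nu\cdot du_\ell=0$, $\nu\cdot d\nu=0$, and the identity $2\,du_\ell\odot d(du_\ell(X))=\cL_Xg_{u_\ell}$. They give
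\[
g_{\hat u}=g_{u_\ell}+\big[dV^2+2V\,du_\ell\odot d\nu-\sg W\big]+E_1+E_2,
\]
where
\[
E_1=\cL_X(g_{u_\ell}-g),\qquad E_2=V^2d\nu^2+2(\nu\,dV+V\,d\nu)\odot dZ+dZ^2 .
\]
Since $g_{u_\ell}-g=-\tilde R-\hat\de g\in O(\de;\la)$, we have
\[
\|E_1\|_0\ls\de\la\|X\|_0+\de\|X\|_1\ls\de^2\Gamma .
\]
Since $\|V\,d\nu\|_0\ls\de$, we have
\[
\|E_2\|_0\ls\de^2+\de^{3/2}\La^m\Gamma+\de^2\Gamma^2 .
\]
Both errors, and the last term in \eqref{eq:modelM}, are $\ls\de^{3/2}\Gamma^2$. By \eqref{eq:small} this is at most $\de\La^{-2J}$. Hence
\begin{equation}\label{eq:newerror}
\|g_{\hat u}-(1-\hat\de)g\|_0\ls\de\La^{2m-2J}=\La^{-1}\hat\de .
\end{equation}

\subsection{Estimating the corrections}

Let $1\leq j\leq L$. By \eqref{eq:vwbounds}, $\|V\|_{j+1}\ls\de^{1/2}\La^{m-J}\hat\Xi^j$. In $\nb^{j+1}(V\nu)$, the terms in which $\nu$ is differentiated are $\ls\de\hat\Xi^j$, by \eqref{eq:normal} and \eqref{eq:VZ}. We also have $\|Z\|_{j+1}\ls\de\Gamma\hat\Xi^j$ and $\|du_\ell\|_j\ls\de^{1/2}\la^j$. By \eqref{eq:small} and $\hat\Xi\geq\La^J\la$, these last three quantities are $\ls\de^{1/2}\La^{-J}\hat\Xi^j$. Therefore
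\begin{equation}\label{eq:newderiv}
\|d\hat u\|_j\ls\de^{1/2}\La^{m-J}\hat\Xi^j=\La^{-1/2}\hat\de^{1/2}\hat\Xi^j .
\end{equation}
If $\de_*$ is small enough, the factors $\La^{-1}$ and $\La^{-1/2}$ in \eqref{eq:newerror} and \eqref{eq:newderiv} absorb the implicit constants. Also $\hat\Xi\hat\de\geq\Xi\de\geq1$. So $\hat u$ has frequency energy levels below $(\hat\Xi,\hat\de)$.

The first two bounds in \eqref{eq:increments} follow from \eqref{eq:moll}, \eqref{eq:normal}, \eqref{eq:VZ} and $\de^{1/2}\Gamma\leq1$. The third follows from the bounds on $\|du\|_1$ and $\|d\hat u\|_1$. This proves the Main Lemma.\qed

\section{The Main Lemma implies the Main Theorem}

We first show that a nearly isometric map can be corrected to an isometric one.

\begin{thm}\label{thm:approx}
Let $0<\alpha<1/5$. There are constants $\de_*>0$ and $C$, depending only on $(M,g)$ and $\alpha$, such that the following holds. Let $0<\de_0\leq\de_*$, and let $u_0:M\to\R^{n+1}$ be smooth with $\|g_{u_0}-(1-\de_0)g\|_0\leq c_0\de_0$. Then for every $\eta>0$ there is an isometric immersion $u\in C^{1,\alpha}$ with
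\[
\|u-u_0\|_0\leq\eta,\qquad\|u-u_0\|_1\leq C\de_0^{1/4}.
\]
\end{thm}

\begin{proof}
Put
\[
\beta=\frac{5J+m+4}{2J-2m-1},\qquad\tau=(2J-2m-1)\ep .
\]
Since $\beta\to5/2$ as $J\to\infty$, we can fix $J\geq m+1$ with $\alpha\beta<1/2$. Then we fix $\ep$ as in \eqref{eq:params}, so small that
\begin{equation}\label{eq:exponent}
\tfrac12-m\ep-\alpha\beta(1+\tau)>0 .
\end{equation}
Let $\de_*$ be given by the Main Lemma, and decrease it so that $\de_*^\tau\leq1/2$.

The map $u_0$ is smooth, so it has frequency energy levels below $(\Xi_0,\de_0)$ for every sufficiently large $\Xi_0$. Iterating the Main Lemma gives maps $u_q$ with levels below $(\Xi_q,\de_q)$, where
\[
\de_{q+1}=\de_q^{1+\tau}\leq\de_q/2,\qquad\Xi_{q+1}=\Xi_q(\de_q/\de_{q+1})^\beta .
\]
Hence $\Xi_q=\Xi_0(\de_0/\de_q)^\beta$. By \eqref{eq:increments} and interpolation between $C^1$ and $C^2$,
\[
\|u_{q+1}-u_q\|_{C^{1,\alpha}}\ls\de_q^{1/2-m\ep}\,\Xi_{q+1}^\alpha\leq\Xi_0^\alpha\,\de_q^{1/2-m\ep-\alpha\beta(1+\tau)} .
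\]
By \eqref{eq:exponent} the right hand side is summable, so $u_q$ converges in $C^{1,\alpha}$ to a map $u$. Since $g_{u_q}\to g$ uniformly, $u$ is isometric.

Summing \eqref{eq:increments} gives $\|u-u_0\|_1\ls\de_0^{1/2-m\ep}\leq\de_0^{1/4}$ and $\|u-u_0\|_0\ls\Xi_0^{-1}$. The constants here do not depend on $u_0$ or $\Xi_0$. It remains to take $\Xi_0$ large.
\end{proof}

\subsection{h-Principle}\label{sec:hprinciple}

To start the iteration we use the Nash--Kuiper theorem \cite{nash,kuiper} in the following form. Let $g'$ be a smooth metric on the compact manifold $M$, and let $\bar u:M\to\R^{n+1}$ be a smooth immersion with $g_{\bar u}<g'$. Then $\bar u$ is a uniform limit of $C^1$ immersions that are isometric for $g'$. These can be taken to be embeddings if $\bar u$ is an embedding.

\begin{proof}[Proof of Theorem~\ref{thm:h}]
Multiplying $\bar u$ by a constant slightly less than $1$, we may assume that $g_{\bar u}<g$. Choose $\de_0\leq\de_*$ so small that $g_{\bar u}<(1-\de_0)g$ and $C\de_0^{1/4}\leq1/4$. Apply the Nash--Kuiper theorem with $g'=(1-\de_0)g$, and approximate the resulting map in $C^1$ by a smooth map $u_0$. We can arrange that
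\[
\|u_0-\bar u\|_0<\eta/2,\qquad\|g_{u_0}-(1-\de_0)g\|_0\leq c_0\de_0 .
\]
Theorem~\ref{thm:approx} now gives an isometric immersion $u\in C^{1,\alpha}$ with $\|u-u_0\|_0\leq\eta'$, where $\eta'<\eta/2$ is as small as we wish.

Suppose that $\bar u$ is an embedding. Embeddings form an open set in $C^1$, so we may take $u_0$ to be one. Let $d$ be the length distance of $g$. Since $g_{u_0}\geq g/2$, there is $r>0$ such that $|u_0(x)-u_0(y)|\geq d(x,y)/2$ whenever $d(x,y)\leq r$. The map $u-u_0$ is $\frac14$-Lipschitz, so $u$ separates such pairs of distinct points. For $d(x,y)\geq r$ we have $|u_0(x)-u_0(y)|\geq r'$ with some $r'>0$ depending only on $u_0$. Choosing $\eta'<r'/2$ makes $u$ separate these pairs as well. Thus $u$ is an injective immersion of a compact manifold, and hence an embedding.
\end{proof}

\appendix
\section{Appendix}

\subsection{The partition of unity}

We prove Lemma~\ref{lem:partition} in three steps.

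\emph{Step 1: one dimension.} Let $\zeta\in C_c^\infty((-2,2))$ be positive on $[-1,1]$, and set
\[
P(t,b)=\sum_{p\in\Z}\zeta^2(t-p)\,e^{b(p-t)} .
\]
For every $t$, the sum contains nonzero terms with $p>t$ and with $p<t$. So $P(t,\cdot)$ has positive second derivative and tends to $\infty$ at $\pm\infty$. Its minimizer $b(t)$ is $1$-periodic, and it is smooth by the implicit function theorem. Put
\[
\chi(t)=\zeta(t)\,e^{-tb(t)/2}\,P(t,b(t))^{-1/2}.
\]
Then
\begin{equation}\label{eq:moment}
\sum_p\chi^2(t-p)=1,\qquad\sum_p(p-t)\,\chi^2(t-p)=0 .
\end{equation}
The second identity is the equation $\partial_bP=0$.

\emph{Step 2: a coarse partition.} The metric $H=\sum_i\xi_i^2$ satisfies $|\nb H|_\xi\ls\la$. Along the segment $y+t(x-y)$, every fixed vector $z$ therefore obeys
\[
\Big|\frac d{dt}H(z,z)\Big|\ls\la\,H(x-y,x-y)^{1/2}H(z,z).
\]
Apply this first with $z=x-y$ and then with arbitrary $z$. We find a constant $r\gtrsim1$ such that $H(y)/2\leq H(x)\leq2H(y)$ for all $x$ in the ellipsoid
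\[
D(y,r)=\{x:\ |x-y|_{H(y)}\leq r/\la\}.
\]
Now follow the standard construction for slowly varying metrics \cite[Section 18.4]{hormander}. Choose a maximal family of points $y_k$ for which the sets $D(y_k,r/100)$ are disjoint. By maximality, the sets $D(y_k,r/10)$ cover $\R^m$. By comparing volumes, each $D(y_k,r)$ meets a bounded number of the others. Take rescaled bump functions that equal $1$ on $D(y_k,r/10)$ and are supported in $D(y_k,r/2)$, and divide them by the square root of the sum of their squares. This gives functions $\psi_k\in\cS(\xi,\la)$ with $\sum_k\psi_k^2=1$.

\emph{Step 3: the fine partition.} For each $k$, let $z_1,\dots,z_m$ be linear coordinates that are orthonormal for $H(y_k)$. Put $\varrho=rh/(8\sqrt m\,\la)$. For $c=(k,p)$ with $p\in\Z^m$, define
\[
\chi_c=\psi_k\prod_{i=1}^m\chi(z_i/\varrho-p_i),
\]
and discard the functions that vanish identically. Let $x_c$ be the point $z=\varrho p$, and let $U_c$ be the cube with center $x_c$ and side $4\varrho$ in these coordinates. This cube meets $D(y_k,r/2)$ and has diameter $rh/(2\la)$, so it lies in $D(y_k,r)$. This proves (b). Property (a) follows by summing first in $p$, using \eqref{eq:moment}, and then in $k$.

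Cubes that meet have comparable shapes, so each one meets a bounded number of others. A countable graph of bounded degree can be colored with a bounded number of colors. Taking the $\gamma_c$ to be these colors proves (c).\qed

\subsection{Glossary}

\begin{center}
\small
\begin{tabular}{lll}
\hline
Symbol & First appearance & Meaning\\
\hline
$\cA_s,\cC_s,\cR_s$ & Section 3.3 & Absorbed, carrying and resting indices\\
$B$ & Proposition~\ref{prop:newton} & Second fundamental form, up to sign and scaling\\
$J$ & \eqref{eq:params} & One stage consists of $6J$ Newton steps\\
$K$ & Section 3.3 & Growth of the anisotropic frequency in one step\\
$\La$ & Lemma~\ref{lem:main} & Factor by which an absorbed piece is reduced\\
$m$ & Section~\ref{sec:notation} & Dimension of a fixed Euclidean space containing $M$\\
$R$ & Proposition~\ref{prop:newton} & Normalized metric error\\
$\cS(\xi,\la)$ & Section 3.1 & Fields of size $1$ and frequency $\la$ in the coframe $\xi$\\
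$\xi,\theta$ & Definition~\ref{defn:state} & Coframes of the previous and the current error\\
$(\Xi,\de)$ & Definition~\ref{defn:levels} & Frequency energy levels\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\small
\bibitem{CHI} W.~Cao, J.~Hirsch and D.~Inauen. A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent. arXiv preprint, 2025.
\bibitem{CS} W.~Cao and L.~Sz\'ekelyhidi, Jr. Global Nash--Kuiper theorem for compact manifolds. \emph{J. Differential Geom.} 122, 2022.
\bibitem{CL} A.~Cheskidov and X.~Luo. Sharp nonuniqueness for the Navier--Stokes equations. \emph{Invent. Math.} 229, 2022.
\bibitem{CDS} S.~Conti, C.~De Lellis and L.~Sz\'ekelyhidi, Jr. $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings. In \emph{Nonlinear Partial Differential Equations}, Abel Symp. 7, Springer, 2012.
\bibitem{DIS} C.~De Lellis, D.~Inauen and L.~Sz\'ekelyhidi, Jr. A Nash--Kuiper theorem for $C^{1,1/5-\delta}$ immersions of surfaces in 3 dimensions. \emph{Rev. Mat. Iberoam.} 34, 2018.
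\bibitem{DSsurvey} C.~De Lellis and L.~Sz\'ekelyhidi, Jr. High dimensionality and h-principle in PDE. \emph{Bull. Amer. Math. Soc.} 54, 2017.
\bibitem{GR} V.~Giri and R.-O.~Radu. The Onsager conjecture in 2D: a Newton--Nash iteration. \emph{Invent. Math.} 238, 2024.
\bibitem{gromov} M.~Gromov. Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. \emph{Bull. Amer. Math. Soc.} 54, 2017.
\bibitem{hormander} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.
\bibitem{inauen} D.~Inauen. Flexibility of codimension one $C^{1,\theta}$ isometric immersions. arXiv preprint, 2026.
\bibitem{isett} P.~Isett. \emph{H\"older Continuous Euler Flows in Three Dimensions with Compact Support in Time}. Ann. of Math. Stud. 196, Princeton University Press, 2017.
\bibitem{IL} P.~Isett and S.~Looi. A proof of Onsager's conjecture for the SQG equation. arXiv preprint, 2024.
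\bibitem{kallen} A.~K\"all\'en. Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.} 16, 1978.
\bibitem{kuiper} N.~H.~Kuiper. On $C^1$-isometric imbeddings I, II. \emph{Indag. Math.} 17, 1955.
\bibitem{LP} M.~Lewicka and M.~R.~Pakzad. Convex integration for the Monge--Amp\`ere equation in two dimensions. \emph{Anal. PDE} 10, 2017.
\bibitem{nash} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60, 1954.
\bibitem{seeley} R.~T.~Seeley. Extension of $C^\infty$ functions defined in a half space. \emph{Proc. Amer. Math. Soc.} 15, 1964.
\end{thebibliography}

\end{document}
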